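\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tg}{\mathrm{tan}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title[Critical Maxwell-Klein-Gordon with angular regularity]{Global well-posedness and modified scattering for the Maxwell-Klein-Gordon system at critical regularity in $(1+3)$ dimensions}
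\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the massless Maxwell-Klein-Gordon system on $\R^{1+3}$ in the Coulomb gauge. We prove global well-posedness for data which are small in an unweighted scale-invariant norm: $\dot H^{1/2}$ for the scalar field and $\dot B^{1/2}_{2,1}$ for the potential, each with $\sigma>1$ angular derivatives. The scalar field scatters after a logarithmic phase correction. The $\dot H^{1/2}$ norm of the potential can be unbounded even for smooth small data. The main step is to show that the current is an exact stream of charge along radial light rays, up to a short range error.
\end{abstract}

\maketitle

\section{Introduction}
A basic question about a geometric wave equation is whether data that are small in a scale-invariant Sobolev norm lead to a global solution, and how this solution behaves for large times. For the Maxwell-Klein-Gordon system on $\R^{1+n}$ there is such a theory when $n\ge4$. It is due to Rodnianski and Tao \cite{rt} for $n\ge6$ and to Krieger, Sterbenz and Tataru \cite{kst} for $n=4$. See \cite{kl,ot} for large energy.

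In the physical dimension $n=3$ the critical space is $\dot H^{1/2}$, and the known results stay above it. Smooth and finite energy solutions are global \cite{em,km}, as are $H^s$ solutions for $s>\sqrt3/2$ \cite{krt}. Machedon and Sterbenz \cite{ms} proved local well-posedness for $s>1/2$. The works on asymptotic behaviour \cite{ls,ckl,yang,yy} assume at least finite weighted energy.

Sterbenz \cite{ster,ster2} showed that angular regularity, which costs nothing in scaling, can compensate for weak dispersion. Hong \cite{hong} proposed to approach the three-dimensional critical problem in this way and studied the model $\Box u=|\nabla|^{-1}Q(\overline u,u)$, where $Q$ is a null form. That model contains neither the Coulomb potential nor the action of the electromagnetic field on the scalar field. Here we treat the full system.

\subsection{The Maxwell-Klein-Gordon system}
The unknowns are a real potential $A=(A_0,\bA)$ and a complex field $\phi$. Let $\Box=\partial_t^2-\Delta$, and let $\mathbf P$ be the projection onto divergence-free fields. In the Coulomb gauge the system is
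\begin{gather}
\Delta A_0=J_0,\qquad \Box\bA=-\mathbf P\bJ,\qquad \nabla\cdot\bA=0,\label{max}\\
(\partial_t+iA_0)\phi=\pi,\qquad (\partial_t+iA_0)\pi=(\nabla+i\bA)^2\phi,\label{kg}
\end{gather}
where $J_0=\operatorname{Im}(\overline\phi\pi)$ and $\bJ=\operatorname{Im}(\overline\phi(\nabla+i\bA)\phi)$. We prescribe $(\phi,\pi)(0)=(\phi_0,\pi_0)$ and a divergence-free pair $\bA[0]$, where $\bA[t]=(\bA,\partial_t\bA)(t)$. The charge $Q=\int J_0\,dx$ is conserved.

Put $\|f\|_{\dot H^s_\sigma}=\|(1-\Delta_{\Sp})^{\sigma/2}f\|_{\dot H^s}$ and
$$
\cH_\sigma=\dot H^{\frac12}_\sigma\times\dot H^{-\frac12}_\sigma,\qquad \|f\|_{\cB^p_\sigma}=\big\|\,\|P_\lambda f\|_{\cH_\sigma}\big\|_{\ell^p_\lambda}.
$$
These norms are invariant under the scaling $(A,\phi)\mapsto\lambda(A,\phi)(\lambda t,\lambda x)$ of the system.

\begin{thm}\label{gwp}
Let $\sigma>1$. Suppose that $\epsilon:=\|(\phi_0,\pi_0)\|_{\cH_\sigma}+\|\bA[0]\|_{\cB^1_\sigma}$ is sufficiently small. Then \eqref{max}--\eqref{kg} has a global solution with $(\phi,\pi)\in C(\R;\cH_\sigma)$ and
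$$
\sup_t\|(\phi,\pi)(t)\|_{\cH_\sigma}+\sup_t\|\bA[t]\|_{\cB^\infty_\sigma}+\big\||x|A\big\|_{L^\infty_{t,x}}\lesssim\epsilon .
$$
It is unique in the class of Definition \ref{adm}, and for $C_0^\infty$ data it is the classical solution. For every $T$, both $(\phi,\pi)\in C([-T,T];\cH_\sigma)$ and $\bA\in L^2_{\rm loc}$ depend continuously on the data.
\end{thm}

In particular the solution is the unique limit of classical solutions. To our knowledge this is the first well-posedness result for the system at the critical regularity in three dimensions, even locally in time. Our second result describes the solution as $t\to+\infty$. Let $S(t)$ be the free wave group.

\begin{thm}\label{scat}
For the solution of Theorem \ref{gwp}, let $\Phi(t)=\frac1{4\pi}\int_1^t\int_{\Sp}A_0(s,s\omega)\,d\omega ds$.
\begin{enumerate}[(i)]
\item The limit of $S(-t)e^{i\Phi(t)}(\phi,\pi)(t)$ exists in $\cH_\sigma$, and $\Phi(t)=-\frac Q{4\pi}\log t+o(\log t)$. If $Q\neq0$, then $\phi$ does not scatter to a free wave.
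\item For each dyadic $\mu$, the limit of $S(-t)P_\mu\bA[t]$ exists in $\cH_\sigma$.
\item There are arbitrarily small $C_0^\infty$ data for which $\|\bA[t]\|_{\cH_0}\gtrsim\sqrt{\log t}$ for all large $t$.
\end{enumerate}
\end{thm}

So the linear scattering in $\cH_\sigma$ which is stated for the model in \cite{hong} fails for both components of the full system. Part (iii) also shows that $\cB^\infty_\sigma$ cannot be replaced by $\cB^2_\sigma$ or $\cB^1_\sigma$ in Theorem \ref{gwp}. We do not claim that the condition $\sigma>1$, or the $\ell^1$ summation for $\bA[0]$, is optimal.

\subsection{Strategy and related ideas}
The potential has size $|x|^{-1}$, which is not integrable along light rays. We show that
\begin{equation}\label{decomp}
A=V\,dt+B+d\Lambda ,
\end{equation}
where $V$ is radial and \emph{determined by the data alone}, $B$ is short range, and $\Lambda$ is bounded. Then $B$ can be found by a contraction. The obstruction to \eqref{decomp} is the interaction of two high frequencies with low frequency output, which has no off-diagonal gain. We prove that, up to terms with a gain, this interaction is a stream of charge along radial light rays. The field of the stream is computed explicitly.

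Frequency-localised local energy spaces are used as in \cite{mt}, and the Morawetz estimate was combined with angular regularity by Rodnianski in the appendix to \cite{ster}. A cancellation between the elliptic and the hyperbolic part of $A$ was discovered in \cite{ms}, and Section \ref{sec:stream} exploits a cancellation of this kind. Subtracting the field of the charge goes back to \cite{ls}. For smooth decaying data in the Lorenz gauge, the logarithmic phase and the concentration of the current on the light cone were found in \cite{ckl}. No result of \cite{hong} is used.

Section \ref{sec:pre} contains preliminaries. Section \ref{sec:lin} treats \eqref{kg} for a given potential, and Section \ref{sec:bil} treats \eqref{max} for the resulting current. Theorems \ref{gwp} and \ref{scat} are proved in Sections \ref{sec:gwp} and \ref{sec:scat}.

\subsection*{Notations}
\begin{enumerate}
\item By time reversal we consider only $t\ge0$. The letters $\lambda,\mu,R$ denote elements of $2^{\mathbb Z}$, and $N\ge1$ is dyadic. We put $\theta(y)=\min\{1,y\}$ and $\Theta(y)=\min\{y,y^{-1}\}$.
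\item We fix $0<\delta<\min\{\frac18,\sigma-1\}$. A smaller positive number, which may change from line to line, is denoted by $\delta'$. Implicit constants may depend on $\sigma$.
\item We write $x=r\omega$ and split vectors as $\bB=B_r\omega+\bB^{\tg}$. We put $\nabla_\omega=r\nabla^{\tg}$ and $\Delta_\omega=\Delta_{\Sp}$. The norm $|f|_p=\|f(t,r\,\cdot)\|_{L^p(\Sp)}$ is regarded as a radial function. A \emph{ray} is a line $t\pm r=s$ in the quadrant $t,r\geq0$.
\end{enumerate}

\section{Preliminaries}\label{sec:pre}

\subsection{Multipliers}
Let $P_\lambda$ be real radial Littlewood-Paley projections to $\lambda/2\le|\xi|\le2\lambda$. We put $f_{<\lambda}=P_{\le\lambda/C}f$ for a large fixed $C$. A function \emph{has frequency $\lambda$} if its Fourier support lies in $|\xi|\approx\lambda$. A \emph{multiplier at frequency $\lambda$} has symbol $M(\xi/\lambda)$, with $M$ in a bounded subset of $C_0^\infty(\R^3\setminus0)$. Its kernel is $O(k_\lambda)$, where $k_\lambda=\lambda^3\la\lambda x\ra^{-20}$. Integration over spheres gives, for $1\le p\le\infty$,
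\begin{equation}\label{ker}
|k_\lambda*f|_p(r)\lesssim\int_0^\infty\frac{\lambda^3\la\lambda(r-r')\ra^{-10}}{\la\lambda r\ra\la\lambda r'\ra}\,|f|_p(r')\,r'^2dr' .
\end{equation}

\subsection{Analysis on the sphere}
Let $H_N$ be the projection onto spherical harmonics of degree $N-1\le\ell<2N-1$. Thus $H_1$ is the spherical mean. On vector fields, $H_N$ projects onto the same representations of the rotation group. Then $H_N$ commutes with every rotation-invariant operation, such as $\nabla$, $\mathbf P$ and $\bB\mapsto B_r$. We say that $f$ has frequency $(\lambda,N)$ if it has frequency $\lambda$ and $f=H_Nf$.

Bernstein's inequality $|H_Nf|_\infty\lesssim N|H_Nf|_2$ gives
\begin{equation}\label{prod}
|H_N(H_{N_1}f\,H_{N_2}g)|_2\lesssim N_{\min}|H_{N_1}f|_2|H_{N_2}g|_2,\qquad N_{\min}=\min\{N,N_1,N_2\}.
\end{equation}
The left side vanishes unless the two largest of $N,N_1,N_2$ are comparable. Since $\sigma>1$, summing over such triples yields
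\begin{equation}\label{sum}
\Big\|N^\sigma\sum_{N_1,N_2}N_{\min}\,a_{N_1}b_{N_2}\Big\|_{\ell^2_N}\lesssim\|N^\sigma a_N\|_{\ell^2}\|N^\sigma b_N\|_{\ell^2}.
\end{equation}

On degree $\ell$ we have $\Delta^{-1}(r^{-2}j)=-\int_0^\infty G_\ell(r,r')j(r')\,dr'$, where
\begin{equation}\label{green}
G_\ell(r,r')=\frac{r_<^\ell}{(2\ell+1)r_>^{\ell+1}},\qquad r_<=\min\{r,r'\},\quad r_>=\max\{r,r'\}.
\end{equation}

\subsection{Adapted function spaces}
We use the weights
$$
w_R=R^{-1}\mathbf 1_{R\le r<2R},\qquad W_s=\frac1r\Big(1-\frac{(t-s)^2}{r^2}\Big)_+^{1/2}\quad(s\in\R).
$$
Put $\|f\|_R^2=\iint w_R|f|^2dxdt$ and
$$
\|f\|_{LE}^2=\sup_R\|f\|_R^2+\sup_s\iint W_s|f|^2dxdt,\qquad\|f\|_X=\|f\|_{L^\infty_tL^2_x}+\|f\|_{LE}.
$$
Let $LE^*$ carry the dual norm. For a radial function $h(t,r)\ge0$, let $\|h\|_\cW$ be the best constant in $\iint h|f|^2dxdt\le C\|f\|_{LE}^2$. Then $\|W_s\|_\cW\le1$ and
$$
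\sup_RR\|f\|_R\lesssim\|f\|_{LE^*}\lesssim\sum_RR\|f\|_R,\qquad\|h\|_\cW\lesssim\sum_RR\sup_{t,\,r\approx R}h .
$$
All the weights are $O(1/r)$ and have uniformly bounded integrals along rays. Testing against functions $g$ with $r|g|_2=h(t\pm r)$ therefore gives
\begin{equation}\label{rayint}
\Big\|\int_{t\pm r=s}r|f|_2\,dt\Big\|_{L^2_s}\lesssim\|f\|_{LE^*}.
\end{equation}

For a function $a=\sum_\mu P_\mu a$ put
$$
[a]=\sup_{\mu,t,r}\mu^{-1}\la\mu r\ra^{7/4}|P_\mu a|_2 .
$$
Summing over $\mu$, we find
\begin{equation}\label{hold}
|a|_2\lesssim\frac{[a]}r,\qquad |a-a_{<\lambda}|_2\lesssim\frac{[a]}{r(\lambda r)^{3/4}},\qquad|\nabla a_{<\lambda}|_2\lesssim\frac{\lambda^2[a]}{\la\lambda r\ra^{7/4}}.
\end{equation}
For a complex potential $B=(B_0,\bB)$ define
\begin{align*}
\|B\|_{0,N}&=[H_NB_0]+\sup_{t,r}\big(r|H_N\bB|_2+r^2|H_N\nabla\cdot\bB|_2+N^{-1}r^2|H_N\partial_tB_r|_2\big),\\
\|B\|_N&=\|B\|_{0,N}+\big\||H_NB_0|_2+|H_NB_r|_2\big\|_\cW .
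\end{align*}
The space $\cS$ of \emph{short range potentials} has norm $\|N^\sigma\|B\|_N\|_{\ell^2_N}$. We define $\cS_0$ in the same way from $\|B\|_{0,N}$. These norms are lower semicontinuous under convergence of distributions. Note that the tangential part of a short range potential need only be $O(1/r)$.

A \emph{gauge function} is a function $\Lambda$ with $\Lambda(0)=0$ such that $\Lambda$ and $r\nabla_{t,x}\Lambda$ are bounded in $H^\sigma(\Sp)$, uniformly in $(t,r)$. The algebra $H^\sigma(\Sp)$ acts on $H^{\pm\sigma}(\Sp)$. By Hardy's inequality, duality and interpolation, multiplication by $e^{i\Lambda(t)}$ is thus uniformly bounded on $\dot H^s_\sigma$ for $|s|\le1$.

\subsection{Auxiliary estimates}
\begin{lem}\label{basic}
Convolution with $k_\lambda$ is uniformly bounded on $LE$, $LE^*$ and $\cW$. If $f$ has frequency $(\lambda,N)$, then
\begin{gather}
\|f\|_R\lesssim\theta(\lambda R/N)\|f\|_{LE},\qquad r|f|_2\lesssim\lambda^{1/2}\theta(\lambda r/N)\|f(t)\|_{L^2},\label{dec}\\
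\|f/r\|_X\lesssim\lambda\|f\|_X,\qquad\|f/r\|_{LE^*}\lesssim\lambda\|f\|_{LE^*}.\label{hardy}
\end{gather}
In \eqref{dec} we may replace $\theta$ by $\Theta$ if, on the left, $f$ is replaced by $\lambda^{-1}\nabla^{\tg}f$. The same holds for $f_r$ when $f$ is a divergence-free field.
\end{lem}
\begin{proof}
By \eqref{ker} we have $\|k_\lambda*w_R\|_\cW\lesssim1$. For $|r-r'|\le r/2$ we have $W_s(t,r')\lesssim W_s(t,r)+|r-r'|^{1/2}r^{-3/2}$, and so $k_\lambda*W_s\lesssim W_s+\lambda\la\lambda r\ra^{-3/2}$. Hence $\|(k_\lambda*|f|^2)^{1/2}\|_{LE}\lesssim\|f\|_{LE}$, which implies the first statement.

For $N\lesssim1$, \eqref{dec} follows from \eqref{ker}. For large $N$ use also $N|f|_2\lesssim r|\nabla f|_2$. The improvements follow from $|\nabla^{\tg}f|_2\lesssim Nr^{-1}|f|_2$ and, in the divergence-free case, from $x\cdot f=-\Delta^{-1}(x\times\nabla)\cdot\operatorname{curl}f$.

In \eqref{hardy} only the region $r<1/\lambda$ needs attention. There $|f|\lesssim\lambda^{3/2}\|f\|_{L^\infty L^2}$, and $|t-s|<r$ on the support of $W_s$. With \eqref{dec} this gives the first bound. For the second, $k_\lambda*(\mathbf 1_{r<1/\lambda}|g|/r)\lesssim\gamma(t)k_\lambda$ with $\|\gamma\|_{L^2}\lesssim\lambda^{-1}\|g\|_{LE}$. Thus $\|k_\lambda*(|g|/r)\|_{LE}\lesssim\lambda\|g\|_{LE}$, and we conclude by duality.
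\end{proof}

\begin{lem}\label{comm}
Let $M$ be a multiplier at frequency $\lambda$, and put $\mathcal C(a,f)=M(af)-a_{<\lambda}Mf$. If $f$ has frequency $\lambda'$, then
$$
\sum_RR\la\lambda R\ra^{1/8}\|\mathcal C(a,f)\|_R\lesssim\Theta(\lambda'/\lambda)^{5/8}[a]\,\big\||f|_\infty\big\|_{LE}.
$$
If $a$ is radial, $|f|_\infty$ may be replaced by $f$.
\end{lem}
\begin{proof}
Normalise both factors on the right to be one. We pair with $g$ such that $\|g\|_R\le\la\lambda R\ra^{1/8}$. By \eqref{ker}, $\|k_\lambda*|g|\|_R\lesssim\theta(\lambda R)\la\lambda R\ra^{1/8}$. If $\lambda'\not\approx\lambda$, only the frequencies of $a$ comparable to $\mu=\max\{\lambda,\lambda'\}$ contribute. The pairing is then bounded by
\begin{equation}\label{offd}
\sum_R\mu R\la\mu R\ra^{-7/4}\theta(\lambda R)\theta(\lambda'R)\la\lambda R\ra^{1/8}\lesssim\Theta(\lambda'/\lambda)^{5/8}.
\end{equation}
If $\lambda'\approx\lambda$, the same argument applies to $M((a-a_{<\lambda})f)$. The remaining commutator is bounded pointwise by
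$$
\int_0^1\!\!\int k_\lambda(y)|y|\,|\nabla a_{<\lambda}(x-\tau y)|\,|f(x-y)|\,dyd\tau .
$$
By Cauchy-Schwarz and \eqref{hold}, its norm $\|\cdot\|_R$ is $O(\lambda\la\lambda R\ra^{-7/4})$, which suffices.
\end{proof}

\section{Linear estimates}\label{sec:lin}
In this section $A=V\,dt+B$ is given. We assume that $V$ is real and radial, and that $[V]\le\epsilon_1$ and $\|B\|_\cS\le\epsilon_1$, where $\epsilon_1$ is a small constant. The potential $B$ may be complex. For a solution of \eqref{kg} put $(u,\dot u)=P_\lambda H_N(\phi,\pi)$ and $\xi_\pm=r\dot u\pm\partial_r(ru)$. Define $f,g$ by
\begin{equation}\label{para}
(\partial_t+iV_{<\lambda})u=\dot u+f,\qquad(\partial_t+iV_{<\lambda})\dot u=\Delta u+g .
\end{equation}

\begin{prop}\label{lin}
For data in $\cH_\sigma$, \eqref{kg} has a unique solution for which
$$
\lambda\|u\|_X+\|\dot u\|_X+\lambda\|f\|_{LE^*}+\|g\|_{LE^*}\le\lambda^{1/2}c_{\lambda,N}
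$$
with $N^\sigma c_{\lambda,N}\in\ell^2_{\lambda,N}$. It depends holomorphically on $B$. We may take $\|N^\sigma c_{\lambda,N}\|_{\ell^2}\lesssim\|(\phi_0,\pi_0)\|_{\cH_\sigma}$, and
\begin{equation}\label{maxray}
\Big\|\sup_{t\pm r=s}|\xi_\pm|_2\Big\|_{L^2_s}\lesssim(N\lambda)^{1/2}c_{\lambda,N}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: one frequency.} We work on $[0,T]$, with constants independent of $T$. Put $\mathcal M=\lambda\|u\|_X+\|\dot u\|_X$ and
$$
\mathcal E=\|(\nabla u,\dot u)(0)\|_{L^2}^2+\mathcal M(\lambda\|f\|_{LE^*}+\|g\|_{LE^*})+\epsilon_1\mathcal M^2 .
$$
We claim that $\mathcal M^2\lesssim\mathcal E$. Since $V$ is real, the density $e=|\dot u|^2+|\nabla u|^2$ satisfies
$$
\partial_te-2\nabla\cdot\operatorname{Re}(\overline{\dot u}\nabla u)=O\big(|\dot u||g|+|\nabla u||\nabla f|+|\nabla V_{<\lambda}||u||\nabla u|\big).
$$
The right side has integral $O(\mathcal E)$ by \eqref{hold}. Hence $\int e\,dx\lesssim\mathcal E$ at each time. Also $(1-|z|)\int e\,dx\lesssim\mathcal E$ on each spacelike cone $t=s+zr$, $|z|<1$. Multiplying the last bound by $\sqrt{1-z^2}/(1-|z|)$ and integrating in $z$ gives $\iint W_se\,dxdt\lesssim\mathcal E$.

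Next we have
\begin{equation}\label{xi}
(\partial_t+iV_{<\lambda}\mp\partial_r)\xi_\pm=r^{-1}\Delta_\omega u+rF_\pm,\qquad F_\pm=g\pm r^{-1}\partial_r(rf)\mp i(\partial_rV_{<\lambda})u .
\end{equation}
With $\Upsilon=|\nabla_\omega u|_2^2$ this gives
$$
\partial_t(|\xi_+|_2^2-|\xi_-|_2^2)-\partial_r(|\xi_+|_2^2+|\xi_-|_2^2-2\Upsilon)+4\Upsilon/r=O\Big(\sum_\pm r|\xi_\pm|_2|F_\pm|_2\Big).
$$
By \eqref{hardy} the integral of the right side in $dr\,dt$ is $O(\mathcal E)$. We integrate over $r>r_0$. Letting $r_0\to0$ gives $\iint\Upsilon r^{-1}drdt\lesssim\mathcal E$. Averaging over $r_0\approx R$ then gives $\|\xi_\pm/r\|_R^2\lesssim\mathcal E$. Integrating $\partial_r(ru)$ from the origin bounds $\|u/r\|_R$ as well. Hence $\|(\nabla u,\dot u)\|_R^2\lesssim\mathcal E$, and the claim follows from Lemma \ref{basic}.

By the same lemma,
\begin{equation}\label{angsrc}
\|r^{-2}\Delta_\omega u\|_{LE^*}\lesssim N\sum_R\|\nabla^{\tg}u\|_R\lesssim N\lambda\|u\|_{LE}.
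\end{equation}
Every ray meets $t=0$ or $t=T$. Integrating the equation for $|\xi_\pm|_2^2$ along rays therefore proves \eqref{maxray}.

\emph{Step 2: the sources.} The contributions of $V$ to $f$ and $g$ are $-i\mathcal C(V,H_N\phi)$ and $-i\mathcal C(V,H_N\pi)$, and Lemma \ref{comm} applies to them. For the terms containing $B$, let $w$ have frequency $(\lambda,N)$ and let $v$ have frequency $(\lambda',N_2)$, both of unit norm in $LE$. Replace $B$ by $H_{N_1}B$ with $\|B\|_{N_1}=1$, and omit the factor $N_{\min}$ of \eqref{prod}. Then
$$
\Big|\iint B_0vw\Big|\lesssim\Theta(\lambda'/\lambda)^{5/8}.
$$
This follows from the $\cW$ bound if $\lambda'\approx\lambda$, and from \eqref{offd} otherwise.

The expression $\iint(2\bB\cdot\nabla v+(\nabla\cdot\bB)v)w$ is antisymmetric in $(v,w)$. We may therefore assume that the derivative falls on the factor with the lower frequency $\underline\lambda$, say $v$. Then
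\begin{align*}
\iint|B_r\partial_rv\,w|&\lesssim\underline\lambda,\qquad\iint|\bB\cdot\nabla^{\tg}v\,w|\lesssim\sum_R\|\nabla^{\tg}v\|_R\lesssim\underline\lambda,\\
\iint r^{-2}|vw|&\lesssim\sum_RR^{-1}\theta(\lambda R)\theta(\lambda'R)\lesssim\underline\lambda\,(1+|\log(\lambda'/\lambda)|).
\end{align*}
The last bound covers $\nabla\cdot\bB$ and, by \eqref{sum}, also $\bB^2$.

After inserting the Sobolev weights, every term has the gain $\Theta(\lambda'/\lambda)^{1/8}$. By \eqref{sum}, the sources are $O(\epsilon_1)$ times the norm of the solution. With Step 1 this proves the a priori estimate and uniqueness.

\emph{Step 3: existence.} The bound on $\partial_tB_r$ has not been used. The remaining part of the $\cS$ norm is uniformly bounded under $P_{\le K}$, by Lemma \ref{basic} and
$$
|\omega\cdot P_{\le K}\bB-P_{\le K}B_r|_2\lesssim K\la Kr\ra^{-2}\sup r|\bB|_2 .
$$
For the potential $P_{\le K}A$, \eqref{kg} is a bounded perturbation of the wave equation in $\cH_\sigma$. Its solution is holomorphic in $B$, and the norms above are finite on bounded time intervals. Steps 1 and 2 give bounds that are uniform in $K$. The argument of the next lemma lets us pass to the limit.
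\end{proof}

Because of the off-diagonal gain, the proposition remains true with an extra weight $\varpi_\lambda$ such that $\varpi_\lambda/\varpi_{\lambda'}\le\Theta(\lambda/\lambda')^{-1/32}$.

\begin{lem}\label{cpt}
Let $(V_n,B_n)$ satisfy the assumptions above and converge as distributions, with $\bB_n$ converging in $L^2_{\rm loc}$. If the data converge in $\cH_\sigma$, then the solutions converge in $C([0,T];\cH_0)$ to the solution of the limiting problem.
\end{lem}
\begin{proof}
Choose $\varpi_\lambda\to\infty$, as $\lambda\to0$ and as $\lambda\to\infty$, so that the data stay bounded. Then only finitely many $(\lambda,N)$ matter, up to a uniformly small error. For each of them the terms $f$, $g$, $V_{<\lambda}u$, $V_{<\lambda}\dot u$ in \eqref{para} have frequency $\lambda$ and are bounded in $\la x\ra^{-1/4}L^2_{t,x}$. Their Duhamel integrals are therefore precompact in $C([0,T];L^2)$. By Step 2 the frequency expansion of each product converges uniformly in $n$, so any limit solves the limiting equation. Uniqueness finishes the proof.
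\end{proof}

We can now say what \eqref{kg} means for a potential of the form \eqref{decomp}, where $\Lambda$ is a gauge function. The solutions with potential $P_{\le K}A$ are gauge transforms of those in Step 3. They converge in $C([0,T];\cH_0)$, and \emph{the solution of \eqref{kg} is by definition this limit}. It does not depend on the decomposition of $A$, and it is the classical solution when $A$ is smooth. It equals $e^{-i\Lambda}$ times the solution of Proposition \ref{lin}. The gauge invariance of $J$, the law $\partial_tJ_0=\nabla\cdot\bJ$ and the conservation of $Q$ pass to the limit.

\section{Bilinear estimates}\label{sec:bil}
Let $A=V\,dt+B$ and $(\phi,\pi)$ be as in Section \ref{sec:lin}, with data of size at most $\epsilon$. Let $(\phi^*,\pi^*)$ solve \eqref{kg} with potential $-A$ and the conjugate data. Put
$$
J_0=\tfrac1{2i}(\phi^*\pi-\pi^*\phi),\qquad\bJ=\tfrac1{2i}(\phi^*\nabla\phi-\phi\nabla\phi^*)+\bB\phi\phi^* .
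$$
This current is conserved and holomorphic in $B$. For real $B$ it is the physical current.

\begin{prop}\label{maxw}
Let $A'$ solve \eqref{max} with this current and $\bA'[0]=0$. Then
$$
A'=V_\circ\,dt+B'+d\Lambda,\qquad[V_\circ]+\|B'\|_\cS+\|d\Lambda\|_{\cS_0}+\sup_t\|\bA'[t]\|_{\cB^\infty_\sigma}\lesssim\epsilon^2 .
$$
Here $V_\circ$ is real and radial, and it is a continuous quadratic function of $(\phi_0,\pi_0)$ alone. The function $\Lambda$ is a gauge function of size $O(\epsilon^2)$. Both $B'$ and $\Lambda$ are holomorphic in $B$ as distributions, and are real when $B$ is real.
\end{prop}

The proof occupies this section. Let $c_{\lambda,N}$ serve for both $\phi$ and $\phi^*$, and put
$$
c_\lambda=\sum_{\lambda'}\Theta(\lambda'/\lambda)^{1/16}\|N^\sigma c_{\lambda',N}\|_{\ell^2_N},\qquad\text{so that}\quad\sum_\lambda c_\lambda^2\lesssim\epsilon^2 .
$$
Let $J_\lambda$ be the quadratic part of the current, with $\phi$ replaced by $P_\lambda\phi$ and $\phi^*$ replaced by $v=\sum_{1/8\le\lambda'/\lambda\le8}P_{\lambda'}\phi^*$, and likewise for $\pi,\pi^*$. Then $J-\sum_\lambda J_\lambda$ consists of the low-high interactions and the cubic term.

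Every object built below from the pair $(\phi,\phi^*)$ is finally replaced by half the difference between it and the same object built from $(\phi^*,\phi)$. This changes neither $J$ nor any estimate, and it makes the objects real when $B$ is real.

\subsection{Radial streaming of the current}
\begin{lem}\label{stream}
There are functions $\beta^\out_\lambda$ on $\R\times\Sp$ and $\beta^\inn_\lambda$ on $(0,\infty)\times\Sp$ such that
\begin{align*}
r^2J_{0,\lambda}&=\beta_\lambda^\inn(t+r)+\beta_\lambda^\out(t-r)+\partial_rm+e_0,\\
r^2J_{r,\lambda}&=\beta_\lambda^\inn(t+r)-\beta_\lambda^\out(t-r)+\partial_tm+e_r .
\end{align*}
The function $\beta_\lambda^\inn$ depends only on $(\phi_0,\pi_0)$, and $m=0$ for $r\le1/\lambda$. If $h$ is one of $\beta_\lambda^\inn$, $\beta_\lambda^\out$, $r^2J_{0,\lambda}(t)$, then
\begin{equation}\label{beta}
\int|H_Nh|_2\,ds\le N^{-\sigma}\alpha_{\lambda,N},\qquad\|\alpha_{\lambda,N}\|_{\ell^2_N}\lesssim c_\lambda^2,\qquad\|h\|_{L^2(dsd\omega)}\lesssim\lambda^{1/2}c_\lambda^2 .
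\end{equation}
Moreover,
\begin{gather}
\sup_t\int_{r\approx R}|e_0|_1dr\lesssim\Theta(\lambda R)^\delta c_\lambda^2,\qquad\iint_{r\approx R}(|e_0|_1+|e_r|_1)\,drdt\lesssim R\la\lambda R\ra^{-\delta}c_\lambda^2,\label{err}\\
\sup_t\int|m|_1dr+\sup_RR^{-1}\iint_{r\approx R}|m|_1drdt\lesssim\lambda^{-1}c_\lambda^2 .\label{mbd}
\end{gather}
\end{lem}

\begin{proof}
\emph{Step 1: covariant transport.} Let $M$ be a multiplier at frequency $\lambda$. Put $(u,\dot u)=M(\phi,\pi)$, $a=(A_0)_{<\lambda}$ and $b=B_r$. Call $h$ \emph{negligible} if
$$
R\|h\|_R\lesssim\lambda^{1/2}(\lambda R)^{-\delta}c_\lambda\qquad\text{for }R\ge1/\lambda .
$$
Since $\sigma>1$, the pieces of $\phi$ and $\pi$ can be estimated in $L^\infty(\Sp)$ or $H^1(\Sp)$ without loss. We have $|a|+|\bB|\lesssim1/r$ and $|\nabla\cdot\bB|\lesssim r^{-2}$. The identity $\partial_r(r^2b)=r^2\nabla\cdot\bB-\nabla_\omega\cdot(r\bB^{\tg})$ gives $|\nabla_{t,x}(b\omega)|_2\lesssim r^{-2}$, and hence $[b\omega]\lesssim1$. We claim that
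\begin{equation}\label{cov}
(\partial_t+ia)u=\dot u+f,\qquad(\partial_t+ia)\dot u=\Delta u+2ib\,\partial_ru+g,
\end{equation}
where $\lambda f$, $\nabla f$ and $g$ are negligible.

Lemma \ref{comm} handles $\mathcal C(A_0,\phi)$, $\mathcal C(A_0,\pi)$ and $\mathcal C(b\omega,\nabla\phi)$. The term $(b\omega-(b\omega)_{<\lambda})\cdot\nabla u$ is negligible by \eqref{hold}. What remains is $Mh$, where $|h|\lesssim r^{-2}(|\phi|+|\nabla_\omega\phi|)$. By \eqref{dec},
$$
\|h\|_R\lesssim R^{-2}\sum_{\lambda'}\lambda'^{-1/2}\theta(\lambda'R)c_{\lambda'}\lesssim R^{-3/2}\Theta(\lambda R)^{-1/16}c_\lambda ,
$$
so $Mh$ is negligible by \eqref{ker}. This proves the claim. The function $r^{-2}\Delta_\omega u$ is negligible too, because $\sum_NN^{1-\sigma}\Theta(\lambda R/N)\lesssim(\lambda R)^{-\delta}$.

Put $\tilde\xi_\pm[u]=r\dot u\pm(\partial_r+ib)(ru)$. By \eqref{cov},
$$
r^{-1}\big(\partial_t+ia\mp(\partial_r+ib)\big)\tilde\xi_\pm[u]\quad\text{is negligible.}
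$$
Indeed, the only further terms are $bf$, $f/r$, and $u$ times one of $\partial_tb$, $\partial_rb$, $b^2$, $b/r$, $\partial_ra$. The same holds for $\phi^*$, with $(a,b)$ replaced by $(-a,-b)$. The coefficients therefore cancel in the product
$$
\tilde p_\pm=\tilde\xi_\pm[P_\lambda\phi]\;\sum_j\omega_j\,\tilde\xi_\pm[\partial_j\Delta^{-1}v],
$$
and we obtain
\begin{equation}\label{trans}
\iint_{r\ge R}|(\partial_t\mp\partial_r)\tilde p_\pm|_1\,drdt\lesssim(\lambda R)^{-\delta}c_\lambda^2\qquad(R\ge1/\lambda).
\end{equation}

\emph{Step 2: comparison with the current.} Let $\dot v$ be the piece of $\pi^*$ that corresponds to $v$. Put
$$
(U,\dot U)=rP_\lambda(\phi,\pi),\quad(Y,\dot Y)=x\cdot\nabla\Delta^{-1}(v,\dot v),\quad p_\pm=(\dot U\pm\partial_rU)(\dot Y\pm\partial_rY).
$$
In the region $r\ge1/\lambda$, write $\simeq$ for equality up to a term whose size in the norms $\|\cdot\|_R$ is smaller by the factor $(\lambda R)^{-1}$. Then $\tilde p_\pm\simeq p_\pm$. The polar form of $\Delta$ gives $\partial_rY\simeq rv$ and $\partial_r\dot Y\simeq r\dot v$. These three relations also hold in $L^2$ (for $p_\pm$, in $L^1$) at each fixed time. By \eqref{cov}, $\partial_tU\simeq\dot U$ and $\partial_t\dot Y\simeq\partial_r(rv)$. Hence
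\begin{align*}
p_+-p_-&=2(\dot U\partial_rY+\dot Y\partial_rU)\simeq4i\,r^2J_{0,\lambda}+2\partial_r(U\dot Y),\\
p_++p_-&=2(\dot U\dot Y+\partial_rU\partial_rY)\simeq4i\,r^2J_{r,\lambda}+2\partial_t(U\dot Y).
\end{align*}
Take a smooth $\chi$ which vanishes on $[0,1]$ and equals one on $[2,\infty)$. Define
$$
m=-\frac{\chi(\lambda r)U\dot Y}{2i},\qquad\beta_\lambda^\inn(s)=\frac{p_+(0,s)}{4i},\qquad\beta_\lambda^\out(s)=-\lim_{t\to\infty}\frac{p_-(t,t-s)}{4i}.
$$
The limit exists in $L^1_{\rm loc}$ by \eqref{trans}. By \eqref{prod}, \eqref{sum} and \eqref{dec}, the functions $p_\pm(t)$ and $r^2J_{0,\lambda}(t)$ satisfy \eqref{beta} uniformly in $t$. So does the limit. The bound \eqref{mbd} is Cauchy-Schwarz.

For $R\ge1/\lambda$, integrate \eqref{trans} outwards along rays, back to $t=0$ for $\tilde p_+$ and forward to $t=\infty$ for $\tilde p_-$. This bounds $\tilde p_+-4i\beta_\lambda^\inn$ and $\tilde p_-+4i\beta_\lambda^\out$ both in $L^1_r$ at fixed $t$ and in $L^1_t$ at fixed $r$. Together with the two identities above it proves \eqref{err}. For $R<1/\lambda$, \eqref{err} follows from \eqref{beta} and the $LE$ bounds.
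\end{proof}

Define $J^\str_\lambda$ by
$$
r^2J^\str_{0,\lambda}=\beta_\lambda^\inn(t+r)+\beta_\lambda^\out(t-r),\qquad r^2\bJ^\str_\lambda=\big(\beta_\lambda^\inn(t+r)-\beta_\lambda^\out(t-r)\big)\omega .
$$
Put $J^\str=(1-H_1)\sum_\lambda J_\lambda^\str$. Since $J^\str$ has zero spherical mean, it is conserved across the origin as well. Let $A^\str$ solve \eqref{max} with this current and $\bA^\str[0]=0$.

\subsection{The vector potential}\label{sec:vec}
We show that $\bA^{\rm rem}=\bA'-\bA^\str$ satisfies
\begin{equation}\label{rem}
\Big\|N^\sigma\sum_\mu\sup_t\|P_\mu H_N\bA^{\rm rem}[t]\|_{\cH_0}\Big\|_{\ell^2_N}\lesssim\epsilon^2 .
\end{equation}
By Lemma \ref{basic}, the left side controls the $\cS$ norm of a divergence-free field. Indeed, a unit piece of frequency $(\mu,N)$ has size $O(1/r)$, its radial part has size $O(r^{-1}\Theta(\mu r/N))$, and the time derivative of its radial part has size $O(Nr^{-2})$.

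By duality we have to estimate $\int_0^T\!\int\bZ\cdot(\bJ-\bJ^\str)$. Here $\bZ$ is a divergence-free free wave of frequency $(\mu,N)$ with $\|\bZ[0]\|_{\cH_0}=1$. Necessarily $N\ge2$. The function $x\cdot\bZ$ is a free wave with energy $O(N^2/\mu)$. Its energy flux through light cones gives
\begin{equation}\label{flux}
\sup_s\int_{t\pm r=s}r^2|Z_r|_2^2\,dr\lesssim\mu^{-1}.
\end{equation}
Since $\nabla\cdot\bZ=0$, the derivative in the quadratic part of $\bJ$ may be placed on either factor. In Cases 1--3 we localise the inputs in frequency, normalise their constants $c_{\lambda,N}$ to be one, and omit the factors $N_{\min}$.

\subsubsection*{Case 1: the cubic term}
Let $\lambda_1\le\lambda_2\le\lambda_3$ be the frequencies of $\bZ,\phi,\phi^*$ in increasing order. We estimate the lowest frequency pointwise and the other two in $LE$. By \eqref{dec} the integral is bounded by
$$
(\lambda_2\lambda_3)^{-1/2}\sum_RR^{-1}\theta(\lambda_1R)\theta(\lambda_2R)\lesssim(\lambda_1/\lambda_3)^{1/2}.
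$$
This is summable as required in \eqref{rem}, using \eqref{sum} twice.

\subsubsection*{Case 2: low-high interactions}
Now the inputs have frequencies $\lambda_1\ll\lambda_2\approx\mu$. We put the derivative on the low frequency factor $u$, of frequency $(\lambda_1,N_1)$, and write $\bZ\cdot\nabla u=Z_r\partial_ru+\bZ\cdot\nabla^{\tg}u$. Estimating $u$ pointwise gives the bound
$$
\frac{\lambda_1}{\lambda_2}\sum_R\big(\Theta(\mu R/N)+\Theta(\lambda_1R/N_1)\big)\lesssim\frac{\lambda_1}{\lambda_2},
$$
which is again summable.

\subsubsection*{Case 3: high-high interactions, gain in the angular frequency}
Consider $\bJ_\lambda$, so that $\mu\lesssim\lambda$. We put the derivative on the factor $u$ with the lower angular frequency $N_1$, and write
$$
r\,\bZ\cdot\nabla u=r\,\bZ\cdot\nabla^{\tg}u-Z_ru+\tfrac12Z_r(\xi_+-\xi_-).
$$
In the first two terms we estimate $\bZ$ pointwise. Their contribution is bounded by
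$$
\sum_R\theta(\mu R/N)\big(\Theta(\lambda R/N_1)+\la\lambda R\ra^{-1}\big)\lesssim\theta(N_1/N)^{1/2}.
$$
The contribution of the third term from $r\approx R$ is $O(\Theta(\mu R/N))$ by Lemma \ref{basic}. It is also $O((N_1/\mu R)^{1/2})$, because \eqref{flux} and \eqref{maxray} give
$$
\iint_{r\approx R}|Z_r|_2^2|\xi_\pm|_2^2\,drdt\lesssim\frac{N_1\lambda}{\mu R^2}.
$$
The smaller of the two bounds sums over $R$ to $O(\theta(N_1/N)^{1/4})$.

In the same way, the integral of $|Z_r|_2$ along any ray is bounded by
$$
\sum_R\min\{\Theta(\mu R/N),(\mu R)^{-1/2}\}\lesssim N^{-1/4}.
$$
We now use \eqref{beta} for $\bJ_\lambda^\str$, and sum over the angular frequencies of the inputs for $\bJ_\lambda$. For all $\mu$ this gives
\begin{equation}\label{crude}
\Big|\iint\bZ\cdot\bJ_\lambda\Big|+\Big|\iint\bZ\cdot\bJ_\lambda^\str\Big|\lesssim N^{-\sigma-\delta}c_\lambda^2 .
\end{equation}
In particular $\sup_t\|\bA^\str[t]\|_{\cB^\infty_\sigma}\lesssim\epsilon^2$.

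\subsubsection*{Case 4: high-high interactions, gain in the frequency}
We claim that
\begin{equation}\label{fine}
\Big|\iint\bZ\cdot(\bJ_\lambda-\bJ_\lambda^\str)\Big|\lesssim N^2\Theta(\mu/\lambda)^\delta c_\lambda^2 .
\end{equation}
Let $\mu\lesssim\lambda$. We have
$$
|\bZ|\lesssim N\mu\la\mu r\ra^{-1},\qquad|Z_r|+\mu^{-1}|\partial_tZ_r|\lesssim N^2\mu\la\mu r\ra^{-2}.
$$
The tangential current satisfies $\iint_{r\approx R}|\bJ_\lambda^{\tg}|\,dxdt\lesssim R\la\lambda R\ra^{-1}c_\lambda^2$, so it contributes $O(N(\mu/\lambda)^{1/2}c_\lambda^2)$. The term $e_r$ contributes $O(N^2(\mu/\lambda)^\delta c_\lambda^2)$ by \eqref{err}. The term $\partial_tm$ contributes $O(N^2(\mu/\lambda)c_\lambda^2)$, by \eqref{mbd} and an integration by parts in time.

If $\mu\gg\lambda$, only $\bJ_\lambda^\str$ contributes. The $L^2$ bound in \eqref{beta} gives the bound $\lambda^{1/2}c_\lambda^2\sum_R\|Z_r\|_R\lesssim(\lambda/\mu)^{1/2}c_\lambda^2$. This proves \eqref{fine}.

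A geometric mean of \eqref{crude} and \eqref{fine} is $N^{-\sigma-\delta/2}\Theta(\mu/\lambda)^{\delta'}c_\lambda^2$. This is summable, and \eqref{rem} follows.

\subsection{The field of the stream}\label{sec:stream}
Put
$$
\Lambda=\int_0^tA_0^\str\,dt',\qquad\bB^\str=\bA^\str-\nabla\Lambda,
$$
so that $A^\str=(0,\bB^\str)+d\Lambda$. Fix $N\ge2$, suppress $H_N$, and put $\alpha=N^{-\sigma}\sum_\lambda\alpha_{\lambda,N}$. Write $j_0=r^2J_0^\str$, $j_r=r^2J_r^\str$ and $\kappa=\int_0^tj_0\,dt'$. Then $r^2\Delta\Lambda=\kappa$ and $|\kappa|_2\lesssim\alpha$. From \eqref{green} and \eqref{ker} we obtain
\begin{equation}\label{Lam}
N^2|\Lambda|_2+Nr|\nabla_{t,x}\Lambda|_2+r^2|\partial_r\partial_t\Lambda|_2+[\partial_t\Lambda]\lesssim\alpha .
\end{equation}
This gives the assertions about $\Lambda$ in Proposition \ref{maxw}. It remains to show that $\|(0,\bB^\str)\|_N\lesssim\alpha$.

Conservation of $J^\str$ gives
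$$
\nabla\cdot\bB^\str=-r^{-2}\kappa,\qquad\Box\bB^\str=-\bJ^\str+\nabla(r^{-2}\kappa).
$$
It follows that $x\cdot\operatorname{curl}\bB^\str=0$ and $r\Box(x\cdot\bB^\str)=\partial_r\kappa-j_r$. The stream also satisfies $\partial_rj_0=\partial_tj_r$, so that $\partial_r\kappa-j_r=-j_r(0,r)$. Thus the source involves only the initial time. On degree $\ell$, the function $\eta=r^2B^\str_r$ solves
$$
\Big(\partial_t^2-\partial_r^2+\frac{\ell(\ell+1)}{r^2}\Big)\eta=-j_r(0,r),\qquad\eta(0)=0,\quad\partial_t\eta(0)=-r^2\partial_rA_0^\str(0).
$$

Let $L_\ell$ be the Legendre polynomial. Put $l_r(s)=L_\ell(s/r)\mathbf 1_{|s|<r}$ and
$$
K_t(r,r')=\tfrac12\int l_r(s-t)\,l_{r'}(s)\,ds .
$$
By the Funk-Hecke formula, $K_t$ is the radial part of a superposition of plane waves, so it solves the homogeneous equation. It is even in $t$. By orthogonality $K_0=rr'G_\ell$, which is the Green function of $-\partial_r^2+\ell(\ell+1)r^{-2}$. Since $r^2\partial_rG_\ell=-\partial_{r'}K_0$, we get
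$$
\eta=\int_0^\infty\Big((K_t-K_0)\,j_r(0,r')-j_0(0,r')\int_0^t\partial_{r'}K_{t'}\,dt'\Big)dr' .
$$
Put
$$
\Pi_\ell(z)=\mathbf 1_{|z|<1}\int_z^1L_\ell=\mathbf 1_{|z|<1}\frac{(1-z^2)L_\ell'(z)}{\ell(\ell+1)} .
$$
We integrate by parts in $s$ and use $\partial_{r'}l_{r'}=-(s/r')\partial_sl_{r'}$. The term from $t'=0$ vanishes by parity, and we find
\begin{equation}\label{eta}
\eta=\frac r2\iint\Pi_\ell\Big(\frac{s-t}r\Big)\Big(j_r+\frac s{r'}j_0\Big)(0,r')\,dl_{r'}(s)\,dr'-\int K_0\,j_r(0,r')\,dr' .
\end{equation}

On $[-1,1]$ we have $L_\ell^2+\frac{(1-z^2)L_\ell'^2}{\ell(\ell+1)}\le1$, because the derivative of the left side has the sign of $z$. Hence $|\Pi_\ell(z)|\le\ell^{-1}(1-z^2)_+^{1/2}$. The measures $|dl_{r'}|$, for $\ell\approx N$, are dominated by a single measure of mass $O(N)$. So there is a positive measure $\nu$ of mass $O(N\alpha)$ such that
$$
|B_r^\str|_2\lesssim\frac1N\int W_s\,d\nu(s)+\frac1N\int\frac{r_<^2}{r^2r_>}|j_r(0,r')|_2\,dr' .
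$$
The right side is $O(\alpha/r)$, and its $\cW$ norm is $O(\alpha)$. Differentiating \eqref{eta} and using $|L_\ell|\le1$ gives $|\partial_t\eta|_2+|\partial_r\eta|_2\lesssim N\alpha$. Finally,
$$
r(\bB^\str)^{\tg}=-\nabla_\omega\Delta_\omega^{-1}(\kappa+\partial_r\eta)
$$
is $O(\alpha)$ in $L^2(\Sp)$. Hence $\|(0,\bB^\str)\|_N\lesssim\alpha$.

\subsection{The Coulomb potential}\label{sec:coul}
By \eqref{ker},
\begin{equation}\label{L1}
|P_\mu\Delta^{-1}(r^{-2}j)|_2\lesssim\mu\la\mu r\ra^{-2}\int|j|_2\,dr' .
\end{equation}
With \eqref{beta}, this gives the required bounds in the norm $[\,\cdot\,]$ for $\Delta^{-1}J_{0,\lambda}$ and $A_0^\str$. By \eqref{dec}, a normalised low-high interaction contributes to $A_0'$ a function of frequency $\lambda_2$ and of size
$$
\lambda_1\la\lambda_1r\ra^{-1}\la\lambda_2r\ra^{-1}\lesssim(\lambda_1/\lambda_2)^{1/4}\lambda_2\la\lambda_2r\ra^{-7/4}.
$$
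This is summable both in $[\,\cdot\,]$ and in $\cW$. It remains to treat $\sum_\lambda\Delta^{-1}J_{0,\lambda}$ in $\cW$.

\subsubsection*{Case 1: $N\ge2$}
Here $G_\ell\lesssim N^{-1}r_<r_>^{-2}$ and $|\partial_{r'}G_\ell|\le r_>^{-2}$. Hence
$$
r\,|H_N\Delta^{-1}(J_{0,\lambda}-J_{0,\lambda}^\str)|_2\lesssim\min\{N^{-\sigma-1},\,N\Theta(\lambda r)^\delta\}\,c_\lambda^2 .
$$
The first bound comes from \eqref{beta}, and the second from \eqref{err} and \eqref{mbd}. The minimum is at most $N^{-\sigma-1/2}\Theta(\lambda r)^{\delta'}$, which suffices.

\subsubsection*{Case 2: $N=1$}
This part is long range, and we have to extract $V_\circ$ from it. We suppress $H_1$ and put $j_\lambda=r^2J_{0,\lambda}$. Define
$$
\beta^\circ_\lambda(s)=\begin{cases}\beta^\inn_\lambda(s),&s>0,\\ j_\lambda(0,-s)-\beta^\inn_\lambda(-s),&s<0,\end{cases}\qquad j^\circ=\sum_\lambda\big(\beta^\inn_\lambda(t+r)+\beta^\circ_\lambda(t-r)\big),
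$$
and $V_\circ=\Delta^{-1}(r^{-2}j^\circ)$. Thus $j^\circ$ is the initial charge, moving freely and reflected at the origin. It depends only on the data, and $[V_\circ]\lesssim\epsilon^2$ by \eqref{L1}.

Put
$$
E_\lambda(t,r)=\int_r^\infty(j_\lambda-r'^2J_{0,\lambda}^\str)\,dr'=-m+\int_r^\infty e_0\,dr' .
$$
Let $\gamma_\lambda(s)=E_\lambda(s,0)$ for $s\ge0$ and $\gamma_\lambda(s)=E_\lambda(0,-s)$ for $s\le0$. With $Q_\lambda(t)=\int_0^\infty j_\lambda\,dr$ we have
\begin{equation}\label{gam}
\gamma_\lambda'=\beta_\lambda^\circ-\beta_\lambda^\out+\mathbf 1_{s>0}Q_\lambda' .
\end{equation}
Low-high interactions carry no total charge. So $\sum_\lambda Q_\lambda=Q/4\pi$ is constant, and the last terms in \eqref{gam} cancel in the sum over $\lambda$. Therefore
$$
\sum_\lambda j_\lambda-j^\circ=\partial_r\sum_\lambda q_\lambda,\qquad q_\lambda=\gamma_\lambda(t-r)-E_\lambda(t,r),\qquad q_\lambda(t,0)=0 .
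$$
It follows that
$$
\sum_\lambda\Delta^{-1}J_{0,\lambda}-V_\circ=-\sum_\lambda\int_r^\infty q_\lambda\frac{dr'}{r'^2}.
$$
We claim that
\begin{equation}\label{qbd}
\sup_t\frac1R\int_{r\approx R}|q_\lambda|\,dr\lesssim\Theta(\lambda R)^\delta c_\lambda^2 .
\end{equation}
Granting this, the $\lambda$-th term of the last sum is $O(r^{-1}\Theta(\lambda r)^\delta c_\lambda^2)$, which is summable in $\cW$.

Let $R\ge1/\lambda$. The bounds for $E_\lambda$, and for $\gamma_\lambda$ on $s<0$, follow directly from \eqref{err} and \eqref{mbd}. For $s\ge0$ we have $|\gamma_\lambda(s)|\le\int|e_0(s,r')|\,dr'$. We average over an interval of length comparable to $R$. The second bound in \eqref{err} handles $r'\le R$, and the first handles $r'>R$.

Let $R<1/\lambda$. By Hardy's inequality, $\|\mathbf 1_I(t)u\|_{LE}\lesssim(\lambda|I|)^{1/2}\|u\|_{L^\infty L^2}$ for $u$ of frequency $\lambda$ and an interval $I$. Together with \eqref{para} and $|V_{<\lambda}|\lesssim\lambda$, this gives
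$$
|Q_\lambda(t)-Q_\lambda(t')|\lesssim(\lambda|t-t'|)^{1/2}c_\lambda^2\qquad\text{for }|t-t'|\le1/\lambda .
$$
By \eqref{gam} and the $L^2$ bound in \eqref{beta}, the same estimate holds for $\gamma_\lambda$ and for $r\mapsto E_\lambda(t,r)$. Since $q_\lambda(t,0)=0$, \eqref{qbd} follows.

Proposition \ref{maxw} is now proved, with
$$
B'=(A_0'-V_\circ-A_0^\str,\ \bA^{\rm rem}+\bB^\str).
$$
Holomorphy holds because each object is a limit of uniformly bounded bilinear expressions in $(\phi,\pi)$ and $(\phi^*,\pi^*)$. \qed

\section{Global well-posedness: Proof of Theorem \ref{gwp}}\label{sec:gwp}
From now on $V=V_\circ$, and $\epsilon\ll\epsilon_1$.

\begin{defn}\label{adm}
A solution on $[0,T]$ is \emph{admissible} if \eqref{decomp} holds on $[0,T]$ with a real gauge function $\Lambda$ and a real $B$ such that $\|B\|_\cS\le\epsilon_1/2$.
\end{defn}

\subsection{Existence and uniqueness}
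Let $\bA^{\rm free}$ be the free wave with data $\bA[0]$. As noted after \eqref{rem}, its $\cS$ norm is $O(\epsilon)$. Put $\mathcal TB=(0,\bA^{\rm free})+B'$.

By Proposition \ref{maxw}, $B\mapsto B'$ is holomorphic on the complex ball $\|B\|_\cS<\epsilon_1$, with values of norm $O(\epsilon^2)$. Cauchy's formula on complex lines gives
$$
\|\mathcal TB_1-\mathcal TB_2\|_\cS\lesssim\epsilon^2\epsilon_1^{-1}\|B_1-B_2\|_\cS
$$
on the ball of radius $\epsilon_1/2$. So $\mathcal T$ has a unique fixed point $B_*$ there. It is real, and $\|B_*\|_\cS\lesssim\epsilon$.

Let $\Lambda_*$ be the corresponding gauge function, and let $(\psi,\dot\psi)$ solve \eqref{kg} with potential $V\,dt+B_*$. Then
$$
A_*=V\,dt+B_*+d\Lambda_*,\qquad(\phi,\pi)=e^{-i\Lambda_*}(\psi,\dot\psi)
$$
solve \eqref{max}--\eqref{kg} and obey the stated bounds.

Suppose that $A=V\,dt+B+d\Lambda$ belongs to an admissible solution on $[0,T]$ with the same data. By gauge invariance, the current associated with $B$ equals the current $J$ of this solution on $[0,T]$. Hence $V\,dt+\mathcal TB$ also differs from $A$ on $[0,T]$ by the differential of a gauge function. By induction, all the iterates $\mathcal T^nB$ produce the current $J$ on $[0,T]$. They converge to $B_*$. So the two solutions have the same current, hence the same potential, hence the same scalar field.

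\subsection{Continuous dependence}
Consider a convergent sequence of data. Then $V_n\to V$. The functions $\Lambda_n$ satisfy \eqref{Lam} and $|\Delta\Lambda_n|\lesssim r^{-2}$, and $\bA_n[t]$ is bounded in $\cB^\infty_\sigma$. Along a subsequence, $\Lambda_n$ converges locally uniformly away from $r=0$, the fields $\nabla\Lambda_n$ and $\bA_n$ converge in $L^2_{\rm loc}$, and $B_n$ converges as a distribution.

By Lemma \ref{cpt}, $(\phi_n,\pi_n)$ converges in $C([0,T];\cH_0)$, so the currents converge. The limit is an admissible solution with the limiting data. By uniqueness the whole sequence converges.

All our estimates remain true if $N^\sigma$ is multiplied by a nondecreasing weight $\varpi_N$ with $\varpi_{2N}\le2^{\delta'}\varpi_N$. We can choose $\varpi_N\to\infty$ so that the sequence of data is still small. This upgrades the convergence to $\cH_\sigma$.

\subsection{Classical solutions}
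Let the data be in $C_0^\infty$, and let $(A^c,\phi^c)$ be the global smooth solution \cite{em,km}. Its current is smooth and has compact support in $x$. Thus $A^c$ is smooth with symbol-type decay, and it is continuous in time for the norms defining $\cS_0$.

By the weighted form of Proposition \ref{lin}, $\sum_\lambda\la\lambda\ra^{\delta'}c_\lambda^2<\infty$. The $L^2$ bound in \eqref{beta} and \eqref{green} show that the $\lambda$-th terms of $V$, $\partial_t\Lambda_*$ and $\partial_r\Lambda_*$ are $O(r^{-1}(\lambda r)^{1/2}c_\lambda^2)$ in $L^2(\Sp)$. For $\partial_r\Lambda_*$ we use $\int\partial_rG_\ell\,dr'=0$ to replace $\kappa(t,r')$ by $\kappa(t,r')-\kappa(t,0)$. Now take a geometric mean with \eqref{Lam}, which has a factor $N^{-1}$ to spare. We find that these three functions are $O(r^{-1+\delta'})$ for $r\le1$, with the angular regularity required in $\cS$.

Suppose that $A^c=A_*$ on $[0,T]$ for some $T\ge0$. We have $\|A_*\|_{\cS_0}\lesssim\epsilon$. By continuity, $D=A^c-A_*$ has $\cS_0$ norm $O(\epsilon)$ on $[T,T+2\tau]$ if $\tau$ is small. Let $\chi$ be a cutoff which equals one on $[T,T+\tau]$, vanishes for $t\ge T+2\tau$ and has $|\chi'|\lesssim1/\tau$. Since $D_r(T)=0$, the bound for $\partial_tD_r$ also controls $\chi'D_r$. So $\|\chi D\|_{\cS_0}\lesssim\epsilon$.

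We turn to the $\cW$ norms. For $r\ge4\tau$ we have $r^{-1}\lesssim W_T$ on the slab $[T,T+2\tau]$. For $r\le4\tau$ write $D=A^c-V\,dt-d\Lambda_*-B_*$. The first three terms contribute $O(\tau^{\delta'})$, and the last contributes $O(\epsilon)$.

Hence $\|B_*+\chi D\|_\cS\lesssim\epsilon$ for small $\tau$. So $A^c$ is admissible on $[0,T+\tau]$, and the two solutions agree there. By continuity they agree for all times. \qed

\section{Asymptotic behaviour: Proof of Theorem \ref{scat}}\label{sec:scat}
We drop the subscript $*$, and put $\mathfrak q(\omega)=\sum_\lambda\int\beta_\lambda^\out(s,\omega)\,ds$.

\subsection{The scalar field}
By Section \ref{sec:coul}, $H_1A_0-V$ is integrable along $r=t$. We may therefore replace $\Phi(t)$ by $\int_1^tV(t',t')\,dt'$. By dominated convergence,
$$
tV(t,t)=-\int_0^\infty j^\circ(t,r')\,\theta(t/r')\,dr'\longrightarrow-\frac Q{4\pi}.
$$
This gives the asymptotics of $\Phi$.

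Fix $(\lambda,N)$ and let $(u,\dot u)=P_\lambda H_N(\psi,\dot\psi)$. By \eqref{angsrc} and \eqref{rayint}, the integral of the right side of \eqref{xi} along the ray $t\pm r=s$ converges absolutely and belongs to $L^2_s$. Incoming rays that reach time $t$ have $s\ge t$, so $\xi_+(t)\to0$ in $L^2(drd\omega)$. By \eqref{hold}, $V_{<\lambda}(t,t-s)-V(t,t)$ is integrable at $t=\infty$ for each $s$. Hence there is $h\in L^2(\R\times\Sp)$ with
$$
e^{i\Phi(t)}\big(r\dot u,\partial_r(ru)\big)-(h,-h)(t-r,\omega)\longrightarrow0\qquad\text{in }L^2(drd\omega).
$$
Integrating from the origin and approximating $h$ by compactly supported functions, we get $\|u(t)/r\|_{L^2}\to0$. Thus also $\|\nabla^{\tg}u(t)\|_{L^2}\to0$.

As $t\to\infty$, $\kappa(t,yt)\to(1-H_1)\mathfrak q\,\mathbf 1_{y<1}$ for $y\ne1$. By \eqref{green} and \eqref{Lam}, $\Lambda(t,(t-s)\omega)$ converges in $H^\sigma(\Sp)$ to some $\Lambda_\infty(\omega)$, locally uniformly in $s$. So $w(t)=e^{i\Phi-i\Lambda}(u,\dot u)$ has the asymptotics displayed above, with the profile $e^{-i\Lambda_\infty}h\in L^2(\R;H^\sigma(\Sp))$.

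We now use the theory of radiation fields \cite{fr,lp}. Every free wave of finite energy has asymptotics of this form, with tangential energy tending to zero. The map from the wave to its profile commutes with rotations and is a multiple of a unitary map onto $L^2(\R\times\Sp)$. Consequently $S(-t)w(t)$ converges in $\dot H^1_\sigma\times L^2_\sigma$. It is bounded in $L^2_\sigma\times\dot H^{-1}_\sigma$, so it converges in $\cH_\sigma$. The sum over $(\lambda,N)$ converges uniformly in time by Proposition \ref{lin}. This proves that the limit in (i) exists.

The limit has charge $Q$. If $Q\ne0$, the limit is nonzero and $e^{i\Phi(t)}$ does not converge, so $\phi$ does not scatter to a free wave.

\subsection{The vector potential}
For fixed input frequencies, each bound in Cases 1--3 of Section \ref{sec:vec} is a convergent sum over $R$. Each term contains a factor $\|v\|_R$, where $v$ is a piece of $\psi$ or $\overline\psi$. On the time interval $[T,\infty)$ this factor becomes $\|\mathbf 1_{t\ge T}v\|_R$, which tends to zero. Dominated convergence proves (ii).

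For (iii), we first show that $\|\bA[T]\|_{\cH_0}^2\gtrsim\log T$ for large $T$ whenever $\mathfrak q$ is not constant. Choose a real spherical harmonic $\mathcal Y$ of degree $\ell\ge1$ with $\int\mathfrak q\mathcal Y\,d\omega\ne0$. Choose a real Schwartz function $\Gamma$ with Fourier support in $\frac12<|\tau|<2$ and $\Gamma(0)\ne0$. Then
$$
\zeta=\mathcal Y(\omega)\int\Pi_\ell\Big(\frac{s-t}r\Big)\Gamma'(s)\,ds
$$
is a free wave of frequency one. The field $\bZ=-\frac1{\ell(\ell+1)}\operatorname{curl}(x\times\nabla\zeta)$ is divergence-free and satisfies $x\cdot\bZ=\zeta$. On the ray $t=r$,
$$
\int_0^\infty Z_r(r,r\omega)\,dr=-\Gamma(0)\mathcal Y(\omega)\int_{-1}^1\frac{\Pi_\ell(z)}{1+z}\,dz=\frac{2(-1)^\ell\,\Gamma(0)}{\ell(\ell+1)}\,\mathcal Y(\omega).
$$
Put $\bZ_\mu=\mu\bZ(\mu t,\mu x)$, and let $\mu\to0$ and $\mu T\to\infty$. The incoming rays have finite length, so they do not contribute in the limit. By dominated convergence,
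$$
\int_0^T\!\!\int\bZ_\mu\cdot\bJ^\str\longrightarrow-\frac{2(-1)^\ell\,\Gamma(0)}{\ell(\ell+1)}\int\mathfrak q\mathcal Y\,d\omega\neq0 .
$$
The pieces of $\bA^{\rm free}+\bA^{\rm rem}$ at frequency $\mu$ tend to zero uniformly in time, by \eqref{rem}. So the part of $\bA[T]$ at frequency $\mu$ is bounded below in $\cH_0$ for $C/T<\mu<1/C$. This gives the lower bound.

It remains to find data for which $\mathfrak q$ is not constant. Take $\bA[0]=0$ and $(\phi_0,\pi_0)=\varepsilon(x_1g,ix_1g)$, where $g\in C_0^\infty$ is real, radial and nonzero. Let $\phi^{\rm free}$ be the free wave with the data for $\varepsilon=1$. Let $\mathfrak q^{\rm free}$ be the corresponding function for $A=0$. It is a multiple of $\omega_1^2$. By \eqref{err} and \eqref{mbd}, $\gamma_\lambda$ tends to zero in the mean at $\pm\infty$. Summing and integrating \eqref{gam} thus gives $\int\mathfrak q^{\rm free}d\omega=\int x_1^2g^2dx\ne0$. So $\mathfrak q^{\rm free}$ is not constant.

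We apply our estimates with $\sigma=3$. Then $[V]+\|B\|_\cS\lesssim\varepsilon^2$ and $|\partial_rV|\lesssim\varepsilon^2r^{-2}$. By Huygens' principle, $\phi^{\rm free}$ is supported in $|t-r|\le C$. Let $T=4C$. By Lemma \ref{cpt} and interpolation, $\varepsilon^{-1}(\psi,\dot\psi)\to\phi^{\rm free}[\,\cdot\,]$ in $C([0,T];\cH_2)$ as $\varepsilon\to0$.

For $t\ge T$ put $\Psi=\int_T^tV(t',t')\,dt'$. Then $e^{-i\Psi}\phi^{\rm free}[t]$ solves \eqref{kg} with potential $V\,dt+B$, up to two errors. The terms containing $B$ are $O(\varepsilon^2)$ in the norms of Step 2 of Proposition \ref{lin}. The term $(V-V(t,t))\phi^{\rm free}[t]$ is $O(\varepsilon^2t^{-3/2})$ in $\cH_2$, so it is integrable in time. The proof of Proposition \ref{lin} therefore gives
$$
\sup_{t\ge T}\big\|\varepsilon^{-1}e^{i\Psi}(\psi,\dot\psi)(t)-\phi^{\rm free}[t]\big\|_{\cH_2}\longrightarrow0 .
$$
The phase cancels in $p_-$, so $\varepsilon^{-2}\mathfrak q\to\mathfrak q^{\rm free}$ in $L^1(\Sp)$. Hence $\mathfrak q$ is not constant for small $\varepsilon$, and (iii) follows. \qed

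\end{document}
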